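\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{pp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\pO}{\partial\Omega}
\newcommand{\Sin}{\Sigma_{\mathrm{in}}}
\newcommand{\Sout}{\Sigma_{\mathrm{out}}}
\newcommand{\hU}{\widehat{\Upsilon}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}

\title[Acoustic imaging with damping in optimal time]{Acoustic imaging with damping in optimal time, without geometric control}
\author{Claude}
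\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a damped acoustic wave equation whose sound speed, damping coefficient and nonlinearity are smooth, independent of time, and unknown.
We prove that the Dirichlet-to-Neumann map, measured for a time $T$ on any open part of the boundary, determines all of them at every point within travel time $T/2$ of that part.
This is the largest set allowed by the finite speed of propagation.
Nothing is assumed about the rays or the shape of the domain, and the nonlinearity may vanish.
In particular, the geometric control condition is not needed in the Gel'fand problem for this damped wave equation.
In a more general setting, we consider a compact Riemannian manifold with arbitrary non-self-adjoint lower order terms, and show that the data for a finite time determine the data for all times.
Combined with the recent solution of the anisotropic Calder\'on problem, this recovers an arbitrary metric, a damping term and a potential from finite time measurements on the whole boundary.
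\end{abstract}

\maketitle

\section{Introduction}

Ultrasound loses energy as it travels through tissue, and at high intensity it also generates harmonics.
The sound speed, the attenuation and the nonlinear response vary from one tissue to another, so each of them can be used to form an image.
A transducer covers only a part of the surface and records for a limited time.
We ask how much of the medium such measurements determine.

Let $\Omega\subset\R^n$, $n\geq 2$, be a bounded connected open set with smooth boundary.
The pressure $p(t,x)$ is modeled by the weakly damped equation of Westervelt type
\begin{equation}\label{eq_model}
\begin{aligned}
\partial_t^2p-c^2(x)\Delta p+b(x)\partial_tp-\sum_{m\geq2}\beta_m(x)\,\partial_t^2(p^m)&=0 &&\text{in }(0,T)\times\Omega,\\
p&=f&&\text{on }(0,T)\times\pO,\\
p=\partial_tp&=0&&\text{on }\{t=0\}.
\end{aligned}
\end{equation}
Here $c>0$ is the sound speed and $b$ is the damping coefficient.
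All coefficients are real and smooth on $\Ob$, and $\sum\beta_m(x)p^m$ converges for small $p$ to a smooth function of $(x,p)$.
The problem is well posed for small smooth $f$, see \cite{DH} and \cite[Appendix]{Zhang}.
Given a nonempty open set $\Sigma\subset\pO$, we define the Dirichlet-to-Neumann map (DN map) and its linearization by
\[
\Lambda f=\partial_\nu p|_{(0,T)\times\Sigma},\qquad
\Upsilon f=\partial_\epsilon\Lambda(\epsilon f)|_{\epsilon=0},\qquad f\in C_0^\infty((0,T)\times\Sigma),
\]
where $\nu$ is the outer unit normal.
Thus $\Upsilon$ is the DN map of the linear damped wave equation.

Without damping, the nonlinear coefficients are recovered in \cite{AUZ,UZ}.
Zhang \cite{Zhang} recovers the damping term together with the nonlinearity, using the interaction of three and four waves in the spirit of \cite{KLU}.
There the sound speed is known, the data are given on the whole boundary, the medium is nontrapping, the boundary is strictly convex, and the nonlinearity satisfies nonvanishing conditions.
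That method also applies to coefficients depending on time.
For the time-independent model \eqref{eq_model}, we show that none of these five assumptions is needed.

\subsection{Main result}
Let $d(x)$ be the travel time from $\Sigma$ to $x$, that is, the distance in $\Ob$ for the metric $c^{-2}dx^2$.
A wave can reach $x$ and return to $\Sigma$ before the time $T$ only if $x$ belongs to
\[
\Omega_T=\{x\in\Ob:\ d(x)<T/2\}.
\]

\begin{thm}\label{thm1}
Let $\Sigma\subset\pO$ be open and nonempty and let $T>0$.
Consider \eqref{eq_model} with coefficients $c^{(k)},b^{(k)},\beta_m^{(k)}$, $k=1,2$, and define $\Omega_T$ using $c^{(1)}$.
\begin{enumerate}[(a)]
\item If $\Upsilon^{(1)}=\Upsilon^{(2)}$, then $c^{(1)}=c^{(2)}$ and $b^{(1)}=b^{(2)}$ in $\Omega_T$.
\item If $\Lambda^{(1)}f=\Lambda^{(2)}f$ for all $f$ in a neighborhood of zero, then in addition $\beta_m^{(1)}=\beta_m^{(2)}$ in $\Omega_T$ for every $m\geq2$.
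\end{enumerate}
\end{thm}

The set $\Omega_T$ is optimal, since two linear media that agree there have the same map $\Upsilon$.
Trapped rays, caustics and shadow zones are allowed, and no ray through $x$ needs to return to $\Sigma$.
The damping term need not be small or of one sign, and in (a) it may be complex valued.

Part (a) is a case of the non-self-adjoint Gel'fand problem, which we now state in general.
Let $(\Ob,g)$ be a smooth compact connected Riemannian manifold with nonempty boundary, and let
\begin{equation}\label{eq_P}
P=\partial_t^2+b\,\partial_t-\Delta_g+X+h,\qquad \cN=\sigma\partial_\nu+\ell .
\end{equation}
The functions $b,h$ and the vector field $X$ are smooth, complex valued and independent of $t$.
The smooth functions $\sigma>0$ and $\ell$ on $\pO$ are included to cover the usual conventions for the Neumann data.
We set $\Upsilon f=\cN u$, where $Pu=0$, $u|_{\R\times\pO}=f$, and $u=0$ for $t<0$.

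\begin{thm}\label{thm2}
Let $g^{(1)},g^{(2)}$ be metrics on $\Ob$, and let $\Sin,\Sout\subset\pO$ be open and nonempty.
There is $T_0<\infty$, depending only on these data, with the following property.
Let $P^{(k)},\cN^{(k)}$ be of the form \eqref{eq_P} with the metrics $g^{(k)}$. If
\begin{equation}\label{eq_finite}
\Upsilon^{(1)}f=\Upsilon^{(2)}f\ \text{ on }(0,T_0)\times\Sout\quad\text{for all }f\in C_0^\infty((0,T_0)\times\Sin),
\end{equation}
then \eqref{eq_finite} also holds with $T_0$ replaced by $+\infty$.
The time $T_0$ can be kept fixed under small $C^1$ perturbations of the metrics.
\end{thm}

The sets $\Sin$ and $\Sout$ may be disjoint.
The theorem makes uniqueness results at a fixed frequency available for finite time measurements.
We record three consequences.
The first two use the uniqueness theorem for the smooth anisotropic Calder\'on problem from the preprint \cite{OAI}, and the third uses \cite{KU}.

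\begin{thm}\label{thm3}
Let $\dim\Omega=n\geq3$, and suppose \eqref{eq_finite} holds with $\Sin=\Sout=\Sigma$.
\begin{enumerate}[(a)]
\item Suppose $\Sigma=\pO$, $X^{(k)}=0$, $\cN^{(k)}=\partial_{\nu^{(k)}}$, and $b^{(k)},h^{(k)}$ are real.
Then there is a diffeomorphism $\Phi$ of $\Ob$, equal to the identity on $\pO$, such that
\[
g^{(1)}=\Phi^*g^{(2)},\qquad b^{(1)}=b^{(2)}\circ\Phi,\qquad h^{(1)}=h^{(2)}\circ\Phi .
\]
\item Suppose $\Sigma$ is arbitrary, $X^{(k)}=0$, $h^{(k)}=0$ and $\cN^{(k)}=\partial_{\nu^{(k)}}$.
Then, for arbitrary damping terms, $g^{(1)}=\Phi^*g^{(2)}$ for a diffeomorphism $\Phi$ equal to the identity on $\Sigma$.
\item Suppose $\Omega\subset\R^n$, $\Sigma=\pO$, and both media have the form
\[
P=\partial_t^2+b\,\partial_t+c^2(-\Delta+Y\cdot\nabla+q),\qquad \cN=\partial_\nu-\tfrac12Y\cdot\nu,
\]
with the Euclidean normal $\nu$.
Then they have the same $c$, $b$, $dY$ and $q+\frac14Y\cdot Y-\frac12\dv Y$, where $Y$ is identified with a one-form.
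\end{enumerate}
\end{thm}

The last two quantities in (c) are invariant under the gauge transformation $P\mapsto\varrho^{-1}P\varrho$.
The recovery of the potential is raised as a question in \cite{Zhang}.
Parts (a) and (c) answer it for these time-independent media.

For self-adjoint operators, the boundary control method of Belishev \cite{Bel} and Belishev--Kurylev \cite{BK}, together with Tataru's unique continuation theorem \cite{T95}, gives uniqueness in optimal time in any geometry, see \cite{KKL}.
The method relies on the fact that the data give the norms of waves.
With damping, the data give only the pairing of a wave with a solution of the transposed equation, and approximate controllability is no longer enough for that argument.
Kurylev and Lassas \cite{KL00} solved the problem with damping under the geometric control condition of Bardos, Lebeau and Rauch \cite{BLR}.
This is the closest earlier result.
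Controllability assumptions also appear in \cite{Eskin,Pestov,KKLO}.
For a constant sound speed see Isakov \cite{Isakov}, and for a recent linearized method see \cite{YY}.
Geometric optics reduces the recovery of the coefficients to ray transforms \cite{SY}, whose inversion again uses geometric hypotheses.
Recent stability results of this kind in nonlinear acoustics are \cite{Wendels,FQZZ}.
Continuation of the data in time is known for self-adjoint operators with $\Sin=\Sout$ \cite{KL02}, and for disjoint sets under exact controllability \cite{LO}.
To our knowledge, Theorems \ref{thm1}--\ref{thm3} are the first finite time results for the linear damped wave equation that put no condition on the rays.

We do not obtain the optimal time for anisotropic media, or when there is a potential or a first order term in $x$.
The time $T_0$ in Theorems \ref{thm2} and \ref{thm3} is finite, but we do not claim that it is sharp.

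The main idea is as follows.
After a Laplace transform in time, data on $(0,T)$ give the stationary data at the frequency $s$ only up to an error of order $e^{-T\operatorname{Re}s}$.
This says nothing directly about a fixed frequency.
For a large parameter $\tau$, we construct approximate stationary solutions that are holomorphic in the whole disc $|s|\leq\rho\tau$, across the spectrum, with $\rho>0$ independent of $\tau$.
If $T$ is large compared with the size of the region, the difference of the data, tested on these solutions, is exponentially small for $s\in[\rho\tau/2,\rho\tau]$.
The two-constants theorem carries this smallness to bounded frequencies, which gives Theorem \ref{thm2}.
For Theorem \ref{thm1}, unique continuation moves the measurements to the edge of the set where the media agree.
Only a short time remains there, but it becomes long after a dilation.
At $s=0$ both equations reduce to the Laplace equation, and we obtain the Euclidean Radon transform of the difference of the coefficients in inverted coordinates.

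Several ingredients are borrowed.
Adding an elliptic variable to handle a spectral parameter is due to Robbiano \cite{Robbiano} and Lebeau--Robbiano \cite{LR}.
The Kelvin transform and the harmonic exponentials are used as in the work of Dos Santos Ferreira, Kenig, Sj\"ostrand and Uhlmann \cite{DKSU} on the linearized local Calder\'on problem, where exponential decay is also propagated by a maximum principle.
For $T=\infty$, Theorem \ref{thm1}(a) follows from their theorem by the classical low frequency expansion.
The link between finite depth and exponentially small errors is familiar from the local Borg--Marchenko theorem \cite{Simon}.

The paper is organized as follows.
Section \ref{sec_prelim} collects the known results that we use.
In Section \ref{sec_holo}, we construct the solutions holomorphic in the frequency.
Section \ref{sec_local} contains the local uniqueness result, and Theorem \ref{thm1} is proved in Section \ref{sec_recover}.
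Theorems \ref{thm2} and \ref{thm3} are proved in Section \ref{sec_time}.

\section{Preliminaries}\label{sec_prelim}

All pairings are bilinear, and a superscript $t$ denotes the formal transpose.
We use without comment the standard energy estimates and the finite speed of propagation for the Dirichlet problem.

\subsection{The stationary problem}\label{subsec_stat}
For $P$ as in \eqref{eq_P}, we write $P(e^{st}U)=e^{st}L(s)U$, so that
\[
L(s)=s^2+sb-\Delta_g+X+h .
\]
The transpose $L^t(s)$ has the same form.
For real $s\geq s_*$, with $s_*$ large, both operators are coercive.
Their Dirichlet problems are then uniquely solvable, and elliptic regularity gives, for each $k\geq0$,
\begin{equation}\label{eq_resolvent}
\|U\|_{H^{k+2}(\Omega)}\leq Cs^{C}\big(\|L(s)U\|_{H^k(\Omega)}+\|U\|_{H^{k+3/2}(\pO)}\big).
\end{equation}
We denote by $G(s)$ the inverse of $L(s)$ with zero Dirichlet data.
The stationary DN map is $\hU(s)f=\cN U$, where $L(s)U=0$ and $U|_{\pO}=f$.
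With $\cN^t=\sigma\partial_\nu+\ell+\sigma g(X,\nu)$, Green's formula reads
\begin{equation}\label{eq_green}
\int_\Omega\big(v\,L(s)u-u\,L^t(s)v\big)\,dV_g=\int_{\pO}\big(u\,\cN^tv-v\,\cN u\big)\,\sigma^{-1}dS_g .
\end{equation}

\subsection{Unique continuation}
Tataru's theorem \cite{T95,T99} gives unique continuation across noncharacteristic hypersurfaces for the operators \eqref{eq_P}.
It does not require self-adjointness.
We use its standard global form, see \cite[Chapter 3]{KKL} for the passage from the local to the global statement.

\begin{pp}\label{pp_tataru}
Let $O\subset\Ob$ be relatively open.
Let $w$ be a smooth solution of $Pw=0$ in $(t_1,t_2)\times O$, with $w=\partial_\nu w=0$ on $(t_1,t_2)\times(\Sigma\cap O)$.
If $x$ is joined to $\Sigma\cap O$ by a path in $O$ of length less than $l$, then $w(t,x)=0$ for $t_1+l<t<t_2-l$.
\end{pp}

\subsection{Two facts about holomorphic functions}
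The first one is the two-constants theorem for the unit disc slit along $[1/2,1]$, after a scaling.

\begin{lm}\label{lm_two}
There is an absolute constant $\theta\in(0,1)$ with the following property.
Suppose $I$ is holomorphic near $\{|s|\leq R\}$, with $|I|\leq M$ on this disc and $|I|\leq\varepsilon M$ on $[R/2,R]$, where $0<\varepsilon\leq1$.
Then $|I(s)|\leq\varepsilon^\theta M$ for $|s|\leq R/4$.
\end{lm}

\begin{lm}\label{lm_radon}
Let $f\in L^\infty(\R^n)$ have compact support, let $\Theta\subset S^{n-1}$ be open and connected, and let $a>0$.
Suppose that for each $\vartheta\in\Theta$,
\[
\int f(y)e^{-\lambda\vartheta\cdot y}\,dy=O(e^{-a\lambda})\quad\text{as }\lambda\to+\infty .
\]
Then $f=0$ almost everywhere in $\{\vartheta\cdot y<a\}$, for each $\vartheta\in\Theta$.
\end{lm}

\begin{proof}
Let $\mathcal{R}f(\vartheta,p)$ be the integral of $f$ over $\{\vartheta\cdot y=p\}$.
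The function
\[
\lambda\mapsto\int_{-\infty}^a\mathcal{R}f(\vartheta,p)\,e^{\lambda(a-p)}\,dp
\]
is entire of exponential type and bounded for $\operatorname{Re}\lambda\leq0$.
It is also bounded for $\lambda>0$, by the assumption and because the corresponding integral over $p>a$ is bounded there.
The Phragm\'en--Lindel\"of principle in the two remaining quadrants shows that it is bounded, and hence constant.
Letting $\lambda\to-\infty$, we see that it is zero.
Thus $\mathcal{R}f=0$ on the set of hyperplanes with $\vartheta\in\Theta$ and $p<a$.
This set is open and connected, and it contains hyperplanes that miss $\supp f$.
The local support theorem \cite{Strichartz,BQ} states that a compactly supported distribution whose Radon transform vanishes on such a set is zero on the union of its hyperplanes.
\end{proof}

\subsection{Carleman estimates}\label{subsec_carleman}
Let $(N,g)$ be a compact connected Riemannian manifold with boundary, with interior $N^o$, and let $\psi\in C^\infty(N;\R)$.
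We consider the pointwise condition
\begin{equation}\label{eq_convex}
d\psi\neq0,\qquad
\nabla^2\psi(\xi,\xi)+\nabla^2\psi(\nabla\psi,\nabla\psi)>0\quad\text{whenever }\xi\perp\nabla\psi,\ |\xi|\leq|\nabla\psi| ,
\end{equation}
in two situations.
\begin{itemize}
\item[(I)] Condition \eqref{eq_convex} holds on $N$. We set $\omega=\emptyset$ and use test functions supported in $N^o$.
\item[(D)] A nonempty open set $\omega\Subset N^o$ is given, \eqref{eq_convex} holds outside a compact subset of $\omega$, and $\partial_\nu\psi<0$ on $\partial N$. We use smooth test functions vanishing on $\partial N$.
\end{itemize}
A weight as in (D) exists for every $\omega$.
Indeed, by \cite[Lemma 1.1]{FI} there is $\psi_0$ that is positive in $N^o$, vanishes on $\partial N$, and has all its critical points in $\omega$.
One takes $\psi=e^{K\psi_0}$ with $K$ large.

Let $L(s)$ be as in Section \ref{subsec_stat}, defined on $N$.
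We introduce a real variable $z$ and set $D_z=-i\partial_z$.
The operator $\cL=L(D_z)$ is elliptic on $\R\times N$, with the principal part of the Laplacian of $dz^2+g$.
For $Z\geq1$ and $\eta>0$, we define
\[
\Psi(z,x)=\psi(x)-\kappa z^2,\qquad \kappa=\eta/Z,\qquad |z|\leq Z .
\]
For $\kappa=0$, condition \eqref{eq_convex} is exactly H\"ormander's subellipticity condition for $\cL$ and $\Psi$.
The gradient and the Hessian of $\kappa z^2$ are bounded by $2\eta$ for $|z|\leq Z$.
Hence we can fix $\eta>0$ so that the subellipticity condition holds for every $Z\geq1$, everywhere in case (I) and outside a compact subset of $\omega$ in case (D).
The choice of $\eta$ depends only on $g,\psi,\omega$, and it remains valid under small $C^1$ perturbations of $g$.
The classical Carleman estimate then gives
\begin{equation}\label{eq_carleman}
\|e^{\tau\Psi}w\|_{L^2(\R\times N)}\leq C\|e^{\tau\Psi}\cL^tw\|_{L^2(\R\times N)}+C\|e^{\tau\Psi}w\|_{L^2(\R\times\omega)},\qquad \tau\geq\tau_0,
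\end{equation}
for test functions $w$ supported in $|z|<Z$.
See \cite[Theorem 28.2.3]{Hormander} for the interior estimate, and \cite{LR}, \cite[Chapter 3]{LLR} for the Dirichlet condition and the global form.
We have dropped the favorable powers of $\tau$.
Only $C$ and $\tau_0$ depend on $Z$ and on the lower order terms.

\section{Solutions holomorphic in the frequency}\label{sec_holo}

In this section, we solve $L(s)r=F_0+sF_1$ up to an exponentially small error, holomorphically in a disc whose radius is proportional to $\tau$.
We write $\osc\psi=\max\psi-\min\psi$.

\begin{pp}\label{pp_holo}
Assume (I) or (D), and let $0<\delta<1$ and $A>0$.
There is $\rho>0$ such that the following holds for all large $\tau$.
Given $F_0,F_1\in L^2(N)$, there are entire functions $r(s),E(s)$ with values in $L^2(N)$ such that
\begin{equation}\label{eq_holo}
L(s)r(s)=F_0+sF_1+E(s)\quad\text{in }N^o\setminus\overline\omega,
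\end{equation}
with the following bounds for $|s|\leq\rho\tau$.
\begin{enumerate}[(a)]
\item In case (I), fix an integer $k$ and a compact set $N'\subset N^o$. If $F_0,F_1$ are smooth, then $r,E$ are smooth in $N^o$, and
\[
\|e^{-\tau\psi}r(s)\|_{C^k(N')}\leq e^{\delta\tau}\cF,\qquad
\|e^{-\tau\psi}E(s)\|_{C^k(N')}\leq e^{-A\tau}\cF,
\]
where $\cF=\sum_j\|e^{-\tau\psi}F_j\|_{C^k(N)}$.
\item In case (D), $r$ is entire with values in $H^2(N)\cap H_0^1(N)$, and
\[
\|r(s)\|_{H^2(N)}\leq e^{(\osc\psi+1)\tau}\cF,\qquad
\|E(s)\|_{L^2(N)}\leq e^{-A\tau}\cF,
\]
where $\cF=\sum_j\|F_j\|_{L^2(N)}$.
\end{enumerate}
The number $\rho$ is independent of $k,N',b,X,h$, and it can be kept fixed under small $C^1$ perturbations of $g$.
The threshold for $\tau$ may depend on all the data except $F_0,F_1$.
\end{pp}

\begin{proof}
With $\eta$ as in Section \ref{subsec_carleman}, we choose first $Z\geq1$ and then $\rho>0$ so that
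\begin{equation}\label{eq_choice}
\frac{\eta Z}{8}\geq A+\osc\psi+1,\qquad
\rho\leq\frac\eta4,\qquad
\rho Z+\frac{\rho^2}{4\kappa}\leq\frac\delta2 .
\end{equation}
This gives the stated dependence of $\rho$.
Let $\gamma(z)=e^{-\kappa\tau z^2}$ and $\mathcal{G}=F_0\gamma+F_1D_z\gamma$.
Then
\begin{equation}\label{eq_gauss}
\int_\R e^{-isz}\mathcal{G}\,dz=(F_0+sF_1)\hat\gamma(s),\qquad
\hat\gamma(s)=\Big(\frac{\pi}{\kappa\tau}\Big)^{1/2}e^{-s^2/(4\kappa\tau)},
\end{equation}
and $\hat\gamma$ has no zeros.
Write $\cF_0=\sum_j\|e^{-\tau\psi}F_j\|_{L^2(N)}$.
On $(-Z,Z)\times N$ we have $\|e^{-\tau\Psi}\mathcal{G}\|_{L^2}\leq C\tau\cF_0$.
By \eqref{eq_carleman} and the Hahn--Banach theorem, there are functions $R$ and $R_\omega$ on $(-Z,Z)\times N$, the second vanishing for $x\notin\omega$, such that
\begin{equation}\label{eq_dual}
\int R\,\cL^tw=\int(\mathcal{G}+R_\omega)w,\qquad
\|e^{-\tau\Psi}R\|_{L^2}+\|e^{-\tau\Psi}R_\omega\|_{L^2}\leq C\tau\cF_0,
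\end{equation}
for all test functions $w$.

Fix $\chi\in C_0^\infty(-Z,Z)$ equal to one on $[-Z/2,Z/2]$.
We take $w=e^{-isz}\chi(z)\varphi(x)$, for which
\[
\cL^tw=e^{-isz}\big(\chi L^t(s)\varphi+(2is\chi'-\chi'')\varphi\big).
\]
We define the entire functions
\begin{align*}
r(s)&=\frac1{\hat\gamma(s)}\int e^{-isz}\chi R\,dz,\qquad\qquad
r_\omega(s)=\frac1{\hat\gamma(s)}\int e^{-isz}\chi R_\omega\,dz,\\
E(s)&=-\frac1{\hat\gamma(s)}\int e^{-isz}\big((2is\chi'-\chi'')R+(1-\chi)\mathcal{G}\big)\,dz .
\end{align*}
By \eqref{eq_gauss} and \eqref{eq_dual}, for every test function $\varphi$ on $N$,
\begin{equation}\label{eq_weak}
\int_Nr\,L^t(s)\varphi=\int_N(F_0+sF_1+E+r_\omega)\varphi .
\end{equation}
This proves \eqref{eq_holo}.

Now let $|s|\leq\rho\tau$.
Then $|e^{-isz}|\leq e^{\rho\tau|z|}$ and $|\hat\gamma(s)|^{-1}\leq C\tau^{1/2}e^{\rho^2\tau/(4\kappa)}$.
The integrand of $E$ is supported in $|z|\geq Z/2$.
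There $\rho\leq\eta/4$ implies
\[
\rho|z|-\kappa z^2\leq-\kappa z^2/2\leq-\eta Z/8 .
\]
It follows from \eqref{eq_choice} and \eqref{eq_dual} that
\begin{equation}\label{eq_L2}
\begin{aligned}
\|e^{-\tau\psi}r\|_{L^2}+\|e^{-\tau\psi}r_\omega\|_{L^2}&\leq C\tau^Ce^{\delta\tau/2}\cF_0,\\
\|e^{-\tau\psi}E\|_{L^2}&\leq C\tau^Ce^{-(A+\osc\psi+1/2)\tau}\cF_0 .
\end{aligned}
\end{equation}

In case (I), we have $\cL R=\mathcal{G}$, so $R$ is smooth.
On a ball of radius $1/\tau$ the weight $e^{\tau\Psi}$ changes by a bounded factor.
Interior elliptic estimates on such balls give
$\|e^{-\tau\Psi}R\|_{C^k(\supp\chi\times N')}\leq C\tau^C\cF$.
Thus the computation leading to \eqref{eq_L2} also applies in $C^k(N')$, which proves (a).

In case (D), equation \eqref{eq_weak} says that $r$ solves
\[
L(s_*)r=F_0+sF_1+E+r_\omega+(L(s_*)-L(s))r
\]
with zero Dirichlet data, in the sense of transposition.
Both $L(s_*)$ and $L^t(s_*)$ are isomorphisms from $H^2\cap H_0^1$ onto $L^2$.
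Hence $r$ is obtained by applying the inverse of $L(s_*)$ to the right-hand side.
Since $L(s_*)-L(s)$ is a multiplication operator of norm $O(\tau^2)$, part (b) follows from \eqref{eq_L2}.
\end{proof}

\section{The local recovery}\label{sec_local}

In this section and the next one, $\Omega\subset\R^n$.
We divide the linear part of \eqref{eq_model} by $c^2$ and write
\[
P=c^{-2}(\partial_t^2+b\,\partial_t)-\Delta,\qquad L(s)=c^{-2}(s^2+sb)-\Delta .
\]
Since $c^2P$ has the form \eqref{eq_P} with $g=c^{-2}dx^2$, the previous results apply.
Transposes are now taken with respect to the Lebesgue measure, so $L^t(s)=L(s)$.
Let $\tilde P,\tilde L(s)$ be a second pair of such operators, with coefficients $\tilde c,\tilde b$.

To treat the linear and the nonlinear coefficients together, we fix an integer $m\geq1$ and a polynomial
\[
V(x,s)=V_0(x)+sV_1(x)+s^2V_2(x),\qquad V_j\in C^\infty(\Ob).
\]
We write $\supp V$ for the union of the supports of the $V_j$, and we set $V=0$ outside $\Ob$.

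\subsection{The integral identity}
Let $\mathcal{I}$ be a bounded open interval, and let $S$ be an open subset either of $\pO$ or of $\Omega$.
A \emph{forward wave generated in} $\mathcal{I}\times S$ is a function $u\in C^\infty(\R\times\Ob)$ that vanishes for large negative $t$ and satisfies
\[
\begin{aligned}
&Pu=0,&&u|_{\R\times\pO}\in C_0^\infty(\mathcal{I}\times S),&&\text{if }S\subset\pO,\\
&Pu\in C_0^\infty(\mathcal{I}\times S),&&u|_{\R\times\pO}=0,&&\text{if }S\subset\Omega .
\end{aligned}
\]
A \emph{backward wave} is defined in the same way with $\tilde P^t$ in place of $P$, and it vanishes for large positive $t$.
Omitting the time variable, we also define the \emph{solutions for $L(s)$ or $\tilde L(s)$ generated in $S$}.

\begin{df}
We say that $V$ is \emph{invisible from} $\mathcal{I}\times S$ if
\begin{equation}\label{eq_invisible}
\int_\R\int_\Omega v\;V(x,\partial_t)(u_1\cdots u_m)\,dx\,dt=0
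\end{equation}
for all forward waves $u_1,\dots,u_m$ and all backward waves $v$ generated in $\mathcal{I}\times S$.
\end{df}

\begin{lm}\label{lm_laplace}
Suppose $V$ is invisible from $(-T_1,T_1)\times S$.
There are $C$ and $k=k(n)$ such that, for large real $s$,
\begin{equation}\label{eq_laplace}
\Big|\int_\Omega V(x,ms)\,U^m\tilde U\,dx\Big|\leq Ce^{-T_1s/4}\,\|U\|_{C^k(\Ob)}^m\|\tilde U\|_{C^k(\Ob)},
\end{equation}
whenever $U$ and $\tilde U$ are solutions for $L(s)$ and $\tilde L(ms)$, respectively, generated in $S$.
\end{lm}

\begin{proof}
We take $k$ large and normalize both norms to be one.
Let $\varphi(t)$ be smooth, with $\varphi=0$ for $t\leq-3T_1/4$ and $\varphi=1$ for $t\geq-T_1/2$.
Let $w$ solve $Pw=[P,\varphi](e^{st}U)$ with zero Dirichlet data and $w=0$ for $t\leq-T_1$.
The energy estimates and the Sobolev embedding give
\[
\|w\|_{C^2([-T_1,T_1]\times\Ob)}\leq Cs^Ce^{-T_1s/2}.
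\]
For $t\leq T_1/2$, the function $u=\varphi e^{st}U-w$ coincides with a forward wave generated in $(-T_1,T_1)\times S$, as we see by cutting off its data at later times.

Set $t_0=T_1/(4m)$ and choose $0\leq\phi\in C_0^\infty(0,t_0)$ with integral one.
Let $v$ be the backward wave whose source, or boundary value, is $\phi(t)$ times that of $\tilde U$.
Then $v=0$ for $t\geq t_0$ and $\|v(t)\|_{L^2}\leq Cs^2e^{C|t|}$.
For large $s$, the uniqueness for the stationary problem gives
\[
\int_\R e^{mst}v\,dt=\alpha\tilde U,\qquad \alpha=\int e^{mst}\phi\,dt\geq1 .
\]
We use \eqref{eq_invisible} with $u_1=\dots=u_m=u$ to obtain
\[
\alpha\int_\Omega V(x,ms)U^m\tilde U\,dx=\int_{-\infty}^{t_0}\int_\Omega v\;V(x,\partial_t)\big(e^{mst}U^m-u^m\big)\,dx\,dt .
\]
The part with $t\geq-T_1$ is $O(s^Ce^{-T_1s/2+(m-1)t_0s})$.
The part with $t\leq-T_1$, where $u=0$, is $O(s^Ce^{-mT_1s})$.
Since $(m-1)t_0<T_1/4$, this proves the lemma.
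\end{proof}

\subsection{Uniqueness near a point}
The next proposition is the main step.
Note that $T_1>0$ may be arbitrarily small.

\begin{pp}\label{pp_local}
Let $W\subset\R^n$ be an open ball disjoint from $\supp V$, let $x_0\in\partial W$, and let $T_1>0$.
Suppose $V$ is invisible from $(-T_1,T_1)\times S$, where either
\begin{enumerate}[(i)]
\item $\overline W\subset\Omega$ and $S=W$, or
\item $W\cap\Omega=\emptyset$ and $x_0\in S\subset\pO$.
\end{enumerate}
Then $V=0$ in a neighborhood of $x_0$.
\end{pp}

\begin{proof}
Suppose not, and let $j$ be the least index such that $V_j$ does not vanish identically near $x_0$.
We extend $c,\tilde c,b,\tilde b$ smoothly across $\pO$.

\emph{Step 1. The weight.}
Let $e_n=(0,\dots,0,1)$ and consider the inversion
\[
y=y(x)=e_n-x/|x|^2 .
\]
It sends $e_n$ to $0$, and $|x|\geq1$ is equivalent to $y_n\geq|y|^2/2$.
We define
\[
\psi=-y_n+Ky_n^2+|y|^2/4,\qquad N=\{x:\ |y(x)|\leq2r_0\}.
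\]
At $x=e_n$ we have $d\psi=-dy_n\neq0$, and the Hessian of $\psi$ in the variable $x$ is $2K\,dy_n\otimes dy_n$ plus a form independent of $K$.
We fix $K$ large, and then $r_0<1/4$ small, so that \eqref{eq_convex} holds on $N$ for the metric $dx^2$, and so that $K|y|\leq1/4$ and $|\psi|\leq1$ on $N$.
Then on $N$,
\begin{equation}\label{eq_weight}
\psi\geq-y_n,\qquad\text{and}\qquad \psi\leq-y_n/4\leq-|y|^2/8\quad\text{if }|x|\geq1 .
\end{equation}
With $\theta$ from Lemma \ref{lm_two}, we set
\[
\mu=r_0^2/100,\qquad \delta=\theta\mu/(18m),\qquad A=2 .
\]
Condition \eqref{eq_convex} is unchanged if the metric is multiplied by a constant.
Proposition \ref{pp_holo} therefore gives one number $\rho>0$ that works in case (I) for all metrics on $N$ that are $C^1$ close to $c(x_0)^{-2}dx^2$ or to $\tilde c(x_0)^{-2}dx^2$.

\emph{Step 2. The dilation.}
We magnify space and time by the same factor $1/\epsilon$ and apply a rigid motion, so that $x_0$ becomes $e_n$ and the image of $W$ contains the unit ball.
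The hypotheses keep their form, with $T_1/\epsilon$ in place of $T_1$.
The speeds are composed with the change of variables, while the damping terms and the $V_i$ are also multiplied by powers of $\epsilon$.
As $\epsilon\to0$, the new speeds converge in $C^1(N)$ to the constants $c(x_0)$ and $\tilde c(x_0)$.
Hence we may fix $\epsilon$ so small that, keeping the old notation for the new objects,
\begin{itemize}
\item Proposition \ref{pp_holo}(a) holds on $N$ for both $L$ and $\tilde L$, with the number $\rho$ of Step 1;
\item $N\subset\Omega$ in case (i), and $N\cap\pO\subset S$ in case (ii);
\item $V_i=0$ on $N$ for $i<j$;
\item the time satisfies
\begin{equation}\label{eq_longtime}
T_1\rho/8\geq4m+1 .
\end{equation}
\end{itemize}
Now $\supp V\subset\{|x|\geq1\}$.
From here on, the constants $C$ may depend on $\epsilon$, and $\tau$ is large.

\emph{Step 3. The local solutions.}
Let $\vartheta$ be a unit vector with $|\vartheta-e_n|<\delta$.
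Choose a unit vector $\vartheta'\perp\vartheta$ and set $\zeta=\vartheta+i\vartheta'$.
Since $\zeta\cdot\zeta=0$, the Kelvin transforms
\[
u_0=|x|^{2-n}e^{-\tau\zeta\cdot y},\qquad \tilde u_0=|x|^{2-n}e^{-m\tau\bar\zeta\cdot y}
\]
are harmonic on $N$.
By \eqref{eq_weight}, we have $|\partial^\alpha u_0|\leq C\tau^{|\alpha|}e^{\tau\psi+\delta\tau}$.
Moreover, $L(s)u_0=s\,c^{-2}(b+s)u_0$.
Proposition \ref{pp_holo} gives $r,E$ with $L(s)r=-c^{-2}(b+s)u_0+E$, and we set
\[
u(s)=u_0+s\,r(s).
\]
Then $u(0)=u_0$ and $L(s)u=sE$.
For $|s|\leq\rho\tau$, $|y|\leq r_0$, and $\alpha$ up to any fixed order, we have
\begin{equation}\label{eq_ubound}
|\partial_x^\alpha u|\leq e^{\tau\psi+3\delta\tau},\qquad
|\partial_x^\alpha L(s)u|\leq e^{(3\delta-1)\tau}.
\end{equation}
The same construction for $\tilde L$ and $\tilde u_0$, with the parameter $m\tau$, gives a family defined in the disc of radius $m\rho\tau$.
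We evaluate it at $ms$ and denote the result by $\tilde u(s)$.
Then $\tilde u(0)=\tilde u_0$, and $\tilde u$, $\tilde L(ms)\tilde u$ satisfy \eqref{eq_ubound} with $m\tau$ in place of $\tau$.

Let $0\leq\chi\leq1$ be smooth, supported in $|y|<r_0$, and equal to one for $|y|\leq r_0/2$.
We define the entire function
\[
J(s)=\int_\Omega V(x,ms)\,(\chi u(s))^m\,\chi\tilde u(s)\,dx .
\]
Since $\psi\leq0$ on $N\cap\supp V$, we have
\begin{equation}\label{eq_Jdisc}
|J(s)|\leq e^{9m\delta\tau}\quad\text{for }|s|\leq\rho\tau .
\end{equation}

\emph{Step 4. Large real frequencies.}
Let $s\in[\rho\tau/2,\rho\tau]$.
Choose a smooth function $\chi_1$ on $N$, equal to one where $\psi\leq-2\mu$ and to zero where $\psi\geq-\mu$.
We write $L(s)(\chi u)=F+H$, where
\[
F=(1-\chi_1)[-\Delta,\chi]u,\qquad H=\chi_1[-\Delta,\chi]u+\chi L(s)u .
\]
By \eqref{eq_weight}, we have $\psi\leq-r_0^2/32<-2\mu$ on $\supp d\chi\cap\{|x|\geq1\}$.
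Hence $F$ has compact support in the open unit ball.
By \eqref{eq_ubound}, the derivatives of $H$ up to any fixed order are $O(e^{(3\delta-\mu)\tau})$.
We define, on $\Ob$,
\[
U=\chi u-G(s)H .
\]
Then $L(s)U=F$ in $\Omega$ and $U=\chi u$ on $\pO$.
In case (i), the boundary value is zero and $F\in C_0^\infty(W)$.
In case (ii), $F=0$ in $\Omega$ and the boundary value belongs to $C_0^\infty(S)$.
So in both cases $U$ is a solution generated in $S$.
With $k$ from Lemma \ref{lm_laplace}, estimate \eqref{eq_resolvent} gives
\[
\|U-\chi u\|_{C^k(\Ob)}\leq e^{(4\delta-\mu)\tau},\qquad \|U\|_{C^k(\Ob)}\leq e^{2\tau}.
\]
In the same way, we obtain a solution $\tilde U$ for $\tilde L(ms)$ generated in $S$, with
\[
\|\tilde U-\chi\tilde u\|_{C^k(\Ob)}\leq e^{m(4\delta-\mu)\tau},\qquad \|\tilde U\|_{C^k(\Ob)}\leq e^{2m\tau}.
\]
On $\supp V$ we have $|\chi u|\leq e^{3\delta\tau}$ and $|\chi\tilde u|\leq e^{3m\delta\tau}$. Therefore
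\[
\Big|J(s)-\int_\Omega V(x,ms)U^m\tilde U\,dx\Big|\leq C\tau^2e^{(8m\delta-\mu)\tau}.
\]
By Lemma \ref{lm_laplace} and \eqref{eq_longtime}, the integral here is bounded by $Ce^{(4m-T_1\rho/8)\tau}\leq Ce^{-\tau}$.
We conclude that
\begin{equation}\label{eq_Jsegment}
|J(s)|\leq e^{(9m\delta-\mu)\tau}\quad\text{for }s\in[\rho\tau/2,\rho\tau].
\end{equation}

\emph{Step 5. The zero frequency.}
Lemma \ref{lm_two}, with \eqref{eq_Jdisc} and \eqref{eq_Jsegment}, gives
\[
|J(s)|\leq e^{(9m\delta-\theta\mu)\tau}=e^{-\theta\mu\tau/2}\quad\text{for }|s|\leq1 .
\]
By Cauchy's inequality, the Taylor coefficients of $J$ at zero satisfy the same bound.
Since $V_i=0$ on $N$ for $i<j$, the coefficient of $s^j$ is
\[
m^j\int V_j\,\chi^{m+1}u_0^m\tilde u_0\,dx
=m^j\int V_j\,\chi^{m+1}|x|^{(m+1)(2-n)}e^{-2m\tau\vartheta\cdot y}\,dx
=\int f(y)e^{-2m\tau\vartheta\cdot y}\,dy .
\]
Here $f$ is $V_j\chi^{m+1}$ times a positive smooth function, written in the variable $y$.
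It is bounded, compactly supported, and independent of $\tau$ and $\vartheta$.
We apply Lemma \ref{lm_radon} with $\lambda=2m\tau$ and $a=\theta\mu/(4m)$, and find that $f=0$ for $y_n<a$.
Thus $V_j$ vanishes near $x_0$, which is a contradiction.
\end{proof}

\section{The recovery of the sound speed, the damping term and the nonlinearity}\label{sec_recover}

\subsection{Moving the measurements into the medium}
We keep the notation of Section \ref{sec_local}, and define $d$ and $\Omega_T$ using the speed $c$.

\begin{pp}\label{pp_global}
Suppose $V$ is invisible from $(0,T)\times\Sigma$, and $c=\tilde c$ in $\Ob\setminus\supp V$.
Then $V=0$ in $\Omega_T$.
\end{pp}

\begin{proof}
Invisibility is preserved by translations in time, and every point of $\Sigma$ has an exterior tangent ball.
Hence, by Proposition \ref{pp_local}(ii), the relatively open set $O=\Ob\setminus\supp V$ contains $\Sigma$.

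Suppose $V$ does not vanish in $\Omega_T$.
Then there is an interior point $x_*\in\supp V$ with $d(x_*)<T/2$.
Choose $l$ with $d(x_*)<l<T/2$, and a path from $\Sigma$ to $x_*$ of length less than $l$ that lies in $\Omega$ except for its initial point.
Let $x_1\in\Omega$ be its first point in $\supp V$.
Take a point $x_2$ of the path shortly before $x_1$, and let $W$ be the largest open ball centered at $x_2$ that misses $\supp V$.
If $x_2$ is close enough to $x_1$, then $\overline W\subset\Omega$, and each point of $W$ is joined to $\Sigma$ by a path in $O$ of length less than $l$.
Lengths in $O$ are the same for $c$ and $\tilde c$.
By construction, there is a point $x_0\in\partial W\cap\supp V$.

We claim that $V$ is invisible from $(l,T-l)\times W$.
We move the waves in \eqref{eq_invisible} one at a time.
First, fix forward waves $u_1,\dots,u_m$ generated in $(0,T)\times\Sigma$, and solve
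\[
\tilde Pw=V(x,\partial_t)(u_1\cdots u_m),\qquad w|_{\R\times\pO}=0,\qquad w=0\ \text{ for }t\leq0 .
\]
By Green's formula, \eqref{eq_invisible} says that $\partial_\nu w=0$ on $(0,T)\times\Sigma$.
Thus $w$ has zero Cauchy data on $(-\infty,T)\times\Sigma$, and $\tilde Pw=0$ in $\R\times O$.
Proposition \ref{pp_tataru} gives $w=0$ in $(-\infty,T-l)\times W$.
If $v$ is a backward wave generated in $(l,T-l)\times W$, then
$\iint v\,\tilde Pw=\iint w\,\tilde P^tv=0$.
So \eqref{eq_invisible} holds for such $v$.

Next, fix such a $v$ together with $u_2,\dots,u_m$, and solve
\[
P^tw=u_2\cdots u_m\,V(x,-\partial_t)v,\qquad w|_{\R\times\pO}=0,\qquad w=0\ \text{ for }t\geq T .
\]
Since \eqref{eq_invisible} holds for every $u_1$ generated in $(0,T)\times\Sigma$, the function $w$ has zero Cauchy data on $(0,\infty)\times\Sigma$.
The source again vanishes in $\R\times O$, so $w=0$ in $(l,\infty)\times W$.
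Hence \eqref{eq_invisible} also holds when $u_1$ is generated in $(l,T-l)\times W$.
This step does not use where the other waves are generated.
Repeating it for $u_2,\dots,u_m$ proves the claim.

Proposition \ref{pp_local}(i), with $T_1=T/2-l$, now shows that $V=0$ near $x_0$.
This contradicts $x_0\in\supp V$.
\end{proof}

\subsection{The first-order linearization}

\begin{proof}[Proof of Theorem \ref{thm1}(a)]
We take $m=1$, $P=P^{(1)}$, $\tilde P=P^{(2)}$ and $V(x,\partial_t)=P^{(2)}-P^{(1)}$. That is,
\[
V_0=0,\qquad
V_1=\frac{b^{(2)}}{(c^{(2)})^2}-\frac{b^{(1)}}{(c^{(1)})^2},\qquad
V_2=\frac1{(c^{(2)})^2}-\frac1{(c^{(1)})^2}.
\]
Let $u^{(1)},u^{(2)}$ be the linear waves in the two media with the same boundary value $f\in C_0^\infty((0,T)\times\Sigma)$.
Their difference $w=u^{(1)}-u^{(2)}$ satisfies $\tilde Pw=V(x,\partial_t)u^{(1)}$.
It has zero Dirichlet data, and $\partial_\nu w=0$ on $(0,T)\times\Sigma$.
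By Green's formula, $V$ is invisible from $(0,T)\times\Sigma$.
The speeds agree outside $\supp V$, so Proposition \ref{pp_global} gives $V_1=V_2=0$ in $\Omega_T$.
\end{proof}

\begin{remark}
With $m=1$ and $\tilde P=P$, Proposition \ref{pp_global} also gives uniqueness in the Born approximation.
At any smooth background $(c,b)$, a perturbation annihilated by the derivative of $(c,b)\mapsto\Upsilon$ vanishes in $\Omega_T$.
\end{remark}

\subsection{The higher order linearization}

\begin{proof}[Proof of Theorem \ref{thm1}(b)]
By part (a), the linear parts agree in $\Omega_T$.
A path from $\Sigma$ cannot leave $\Omega_T$ before its length reaches $T/2$.
Hence the function $\bar d=\min(d,T/2)$ is the same for the two media.
The set
\[
\mathcal{D}=\{(t,x):\ t+\bar d(x)<T\}
\]
contains the causal past of each of its points, in both media.

Let $f=\sum_{i=1}^m\epsilon_if_i$, with $f_i\in C_0^\infty((0,T)\times\Sigma)$.
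The mixed derivatives of $p^{(k)}$ at $\epsilon=0$ solve the linear problems obtained by differentiating \eqref{eq_model}.
They are supported in $\{t\geq\bar d(x)\}$, and the intersection of this set with $\mathcal{D}$ lies in $\R\times\Omega_T$.
Let $u_i$ be the forward wave for $P^{(1)}$ with boundary value $f_i$.

We argue by induction on $m\geq2$, and assume that $\beta_j^{(1)}=\beta_j^{(2)}$ in $\Omega_T$ for $2\leq j<m$.
Order by order, the mixed derivatives of $p^{(1)}$ and $p^{(2)}$ of order less than $m$ solve the same problems in $\mathcal{D}$, so they coincide there.
It follows that $w=\partial_{\epsilon_1}\cdots\partial_{\epsilon_m}(p^{(1)}-p^{(2)})|_{\epsilon=0}$ satisfies
\[
P^{(1)}w=V_2\,\partial_t^2(u_1\cdots u_m)\quad\text{in }\mathcal{D},\qquad
V_2=m!\,(c^{(1)})^{-2}\big(\beta_m^{(1)}-\beta_m^{(2)}\big).
\]
Moreover, $w$ has zero Dirichlet data, and $\partial_\nu w=0$ on $(0,T)\times\Sigma$.
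We take $P=\tilde P=P^{(1)}$ and $V=s^2V_2$.
Every backward wave generated in $(0,T)\times\Sigma$ is supported in $\mathcal{D}$.
Thus Green's formula shows that $V$ is invisible from $(0,T)\times\Sigma$, and Proposition \ref{pp_global} gives $\beta_m^{(1)}=\beta_m^{(2)}$ in $\Omega_T$.
\end{proof}

\section{The continuation in time and the anisotropic problem}\label{sec_time}

We return to the general operators \eqref{eq_P} and the notation of Section \ref{subsec_stat}.

\subsection{The continuation in time}

\begin{lm}\label{lm_dn}
Suppose \eqref{eq_finite} holds for some $T_0>4$.
Then for large real $s$, and for all $f\in H^{3/2}(\pO)$ with compact support in $\Sin$,
\[
\|(\hU^{(1)}(s)-\hU^{(2)}(s))f\|_{L^2(\Sout)}\leq Ce^{-(T_0-4)s}\|f\|_{H^{3/2}(\pO)} .
\]
\end{lm}

\begin{proof}
By density, we may assume that $f$ is smooth.
Let $L^{(k)}(s)U^{(k)}=0$ with boundary value $f$.
Let $\varphi(t)$ be smooth, equal to zero for $t\leq1$ and to one for $t\geq2$.
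The wave with boundary value $\varphi e^{st}f$ is $\varphi e^{st}U^{(k)}-w^{(k)}$, where $w^{(k)}$ has zero initial and Dirichlet data and
\[
P^{(k)}w^{(k)}=(\varphi''+2s\varphi'+b^{(k)}\varphi')e^{st}U^{(k)} .
\]
The energy estimates for $w^{(k)}$ and $\partial_tw^{(k)}$, elliptic regularity, and \eqref{eq_resolvent} give
\[
\|w^{(k)}(T_0-1)\|_{H^2(\Omega)}\leq Cs^Ce^{2s}\|f\|_{H^{3/2}} .
\]
By \eqref{eq_finite} and causality, the Neumann data of the two waves agree on $\Sout$ at the time $T_0-1$.
Dividing this equality by $e^{(T_0-1)s}$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We push the boundary outward over a relatively compact part of $\Sin$.
This gives a smooth compact connected manifold $N^{(1)}\supset\Ob$ with $\pO\setminus\partial N^{(1)}\Subset\Sin$.
We extend the coefficients of $P^{(1)}$ to $N^{(1)}$, using an extension operator continuous in $C^1$.
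We choose a nonempty open set $\omega^{(1)}$ whose closure lies in the interior of $N^{(1)}\setminus\Ob$, and a weight $\psi^{(1)}$ as in (D).
In the same way, we define $N^{(2)},\omega^{(2)},\psi^{(2)}$ for the second medium, using $\Sout$.
We set
\[
C_0=\osc\psi^{(1)}+\osc\psi^{(2)}+3,\qquad A=(C_0+1)/\theta .
\]
Let $\rho$ be given by Proposition \ref{pp_holo} for both manifolds, with this $A$ and $\delta=1/2$, and define
\[
T_0=4+2A/\rho .
\]
This number has the dependence stated in the theorem.

Fix a large real number $s_0$ and functions $f_0\in C_0^\infty(\Sin)$, $f_0'\in C_0^\infty(\Sout)$.
Let $u_0,v_0$ solve $L^{(1)}(s_0)u_0=0$ and $L^{(2)t}(s_0)v_0=0$ in $\Omega$, with boundary values $f_0$ and $f_0'$.
Note that
\[
L^{(1)}(s)u_0=(s-s_0)(s+s_0+b^{(1)})u_0 .
\]
We apply Proposition \ref{pp_holo}(b) on $N^{(1)}$, with $F_0=-(s_0+b^{(1)})u_0$ and $F_1=-u_0$ extended by zero, and set
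\[
u(s)=u_0+(s-s_0)\,r(s)|_\Omega .
\]
We construct $v(s)$ from $v_0$ in the same way, using $L^{(2)t}$ on $N^{(2)}$.
Both functions are entire with values in $H^2(\Omega)$.
Their boundary values $f(s)$ and $f'(s)$ have compact supports in $\Sin$ and $\Sout$, respectively.
For $|s|\leq\rho\tau$,
\begin{equation}\label{eq_uv}
\begin{gathered}
\|u\|_{H^2}\leq C\tau e^{(\osc\psi^{(1)}+1)\tau},\qquad
\|v\|_{H^2}\leq C\tau e^{(\osc\psi^{(2)}+1)\tau},\\
\|L^{(1)}(s)u\|_{L^2}+\|L^{(2)t}(s)v\|_{L^2}\leq C\tau e^{-A\tau}.
\end{gathered}
\end{equation}
Let $\langle\cdot,\cdot\rangle$ be the pairing on $\pO$ for the measure $(\sigma^{(2)})^{-1}dS_{g^{(2)}}$.
We consider the entire function
\[
I(s)=\langle\cN^{(1)}u(s),f'(s)\rangle-\langle f(s),\cN^{(2)t}v(s)\rangle .
\]
By \eqref{eq_uv}, we have $|I(s)|\leq e^{C_0\tau}$ for $|s|\leq\rho\tau$ and large $\tau$.

For real $s\geq s_*$, let $U$ solve $L^{(2)}(s)U=0$ with boundary value $f(s)$.
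The function $u-G^{(1)}(s)L^{(1)}(s)u$ is the corresponding solution in the first medium.
Applying \eqref{eq_green} to $U$ and $v$, we obtain
\begin{equation}\label{eq_I}
\begin{aligned}
I(s)={}&\big\langle(\hU^{(1)}(s)-\hU^{(2)}(s))f,\,f'\big\rangle\\
&+\big\langle\cN^{(1)}G^{(1)}(s)L^{(1)}(s)u,\,f'\big\rangle+\int_\Omega U\,L^{(2)t}(s)v\,dV_{g^{(2)}} .
\end{aligned}
\end{equation}
For $s\in[\rho\tau/2,\rho\tau]$ we have $(T_0-4)s\geq A\tau$.
Thus Lemma \ref{lm_dn}, \eqref{eq_resolvent} and \eqref{eq_uv} give $|I(s)|\leq e^{(C_0-A)\tau}$ on this segment.
By Lemma \ref{lm_two}, for large $\tau$,
\[
|I(s_0)|\leq e^{(C_0-\theta A)\tau}=e^{-\tau}.
\]
At $s=s_0$, the last two terms of \eqref{eq_I} vanish.
So $I(s_0)=\langle(\hU^{(1)}(s_0)-\hU^{(2)}(s_0))f_0,f_0'\rangle$, which does not depend on $\tau$.
Letting $\tau\to\infty$, we conclude that for all large real $s$,
\begin{equation}\label{eq_allfreq}
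\hU^{(1)}(s)f=\hU^{(2)}(s)f\ \text{ on }\Sout,\qquad f\in C_0^\infty(\Sin).
\end{equation}
Finally, let $f\in C_0^\infty((0,\infty)\times\Sin)$.
Then $\Upsilon^{(k)}f$ grows at most exponentially in $t$, and its Laplace transform is $\hU^{(k)}(s)$ applied to the Laplace transform of $f$.
The theorem follows from \eqref{eq_allfreq} and the injectivity of the Laplace transform.
\end{proof}

\subsection{The recovery of the metric and the potential}
We use the following results, all for $n\geq3$.
\begin{itemize}
\item[(E1)] \cite{OAI}. Suppose two smooth metrics on a compact connected manifold with boundary have the same Dirichlet energy form $\int\langle du,dv\rangle_g\,dV_g$, on harmonic functions with prescribed boundary values supported in a nonempty open set $\Sigma$. Then they are isometric by a diffeomorphism equal to the identity on $\Sigma$.
\item[(E2)] \cite{KU}. Let $\Omega\subset\R^n$ be bounded and open. The Cauchy data on $\pO$ of $(-i\nabla+\mathcal{A})^2+Q$, with bounded complex $\mathcal{A}$ and $Q$, determine $d\mathcal{A}$ and $Q$. The Neumann data here are $(\partial_\nu+i\mathcal{A}\cdot\nu)u$.
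\item[(E3)] \cite{Lionheart}. A conformal diffeomorphism of a compact connected Riemannian manifold with boundary is the identity if it fixes the boundary pointwise.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm3}]
In all three cases we have \eqref{eq_allfreq}.
In (a) and (b), the principal symbol of $\hU^{(k)}(s)$ is the norm of the boundary metric \cite{LU}.
Hence the two metrics induce the same surface measure $dS$ on $\Sigma$.

(a) For large real $s$, the function $Q^{(k)}=s^2+sb^{(k)}+h^{(k)}$ is positive.
By the maximum principle, the solution of $L^{(k)}(s)w_s^{(k)}=0$ with boundary value one is positive on $\Ob$.
Set
\[
g_s^{(k)}=(w_s^{(k)})^{4/(n-2)}g^{(k)} .
\]
We use the identity
\begin{equation}\label{eq_conformal}
\Delta_{w^{4/(n-2)}g}(u/w)=w^{-2n/(n-2)}(w\Delta_gu-u\Delta_gw),\qquad w>0 .
\end{equation}
It shows that $u/w_s^{(k)}$ is harmonic for $g_s^{(k)}$ exactly when $L^{(k)}(s)u=0$.
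Therefore the energy form of $g_s^{(k)}$ on the boundary values $f,f'$ is
\[
\int_{\pO}\big(\hU^{(k)}(s)f-f\,\hU^{(k)}(s)1\big)f'\,dS ,
\]
which is independent of $k$.
By (E1), we have $g_s^{(1)}=\Phi_s^*g_s^{(2)}$, with $\Phi_s$ equal to the identity on $\pO$.
Each $\Phi_s$ is conformal from $g^{(1)}$ to $g^{(2)}$, so by (E3) the map $\Phi=\Phi_s$ does not depend on $s$.
We pull the second medium back by $\Phi$. Then
\[
g^{(2)}=\varrho^{4/(n-2)}g^{(1)},\qquad w_s^{(2)}=w_s^{(1)}/\varrho,
\]
where $\varrho>0$ is independent of $s$.
Applying \eqref{eq_conformal} with $w=\varrho$ and $u=w_s^{(1)}$, we get
\[
\varrho^{4/(n-2)}\big(s^2+sb^{(2)}+h^{(2)}\big)=s^2+sb^{(1)}+h^{(1)}-\varrho^{-1}\Delta_{g^{(1)}}\varrho
\]
for all large $s$.
The coefficient of $s^2$ gives $\varrho=1$.
The other two coefficients then give $b^{(1)}=b^{(2)}$ and $h^{(1)}=h^{(2)}$.

(b) By the analytic Fredholm theorem, $\hU^{(k)}(s)$ is meromorphic in $\mathbb{C}$.
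It is regular at zero, since $L^{(k)}(0)=-\Delta_{g^{(k)}}$.
Thus \eqref{eq_allfreq} extends to $s=0$, and (E1) applies.

(c) We have $c^{-2}L(s)=(-i\nabla+\mathcal{A})^2+Q$ and $\cN=\partial_\nu+i\mathcal{A}\cdot\nu$, where
\[
\mathcal{A}=\tfrac i2Y,\qquad Q=c^{-2}s^2+c^{-2}b\,s+q+\tfrac14Y\cdot Y-\tfrac12\dv Y .
\]
By \eqref{eq_allfreq} and (E2), the two media have the same $d\mathcal{A}$, and the same $Q$ for all large $s$.
Comparing the coefficients of this polynomial in $s$ finishes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AUZ} S. Acosta, G. Uhlmann and J. Zhai, \emph{Nonlinear ultrasound imaging modeled by a Westervelt equation}, SIAM J. Appl. Math. 82 (2022), 408--426.

\bibitem{BLR} C. Bardos, G. Lebeau and J. Rauch, \emph{Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary}, SIAM J. Control Optim. 30 (1992), 1024--1065.

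\bibitem{Bel} M. I. Belishev, \emph{An approach to multidimensional inverse problems for the wave equation}, Dokl. Akad. Nauk SSSR 297 (1987), 524--527.

\bibitem{BK} M. I. Belishev and Y. V. Kurylev, \emph{To the reconstruction of a Riemannian manifold via its spectral data (BC-method)}, Comm. Partial Differential Equations 17 (1992), 767--804.

\bibitem{BQ} J. Boman and E. T. Quinto, \emph{Support theorems for real-analytic Radon transforms}, Duke Math. J. 55 (1987), 943--948.

\bibitem{DH} C. M. Dafermos and W. J. Hrusa, \emph{Energy methods for quasilinear hyperbolic initial-boundary value problems. Applications to elastodynamics}, Arch. Rational Mech. Anal. 87 (1985), 267--292.

\bibitem{DKSU} D. Dos Santos Ferreira, C. E. Kenig, J. Sj\"ostrand and G. Uhlmann, \emph{On the linearized local Calder\'on problem}, Math. Res. Lett. 16 (2009), 955--970.

\bibitem{Eskin} G. Eskin, \emph{Inverse hyperbolic problems with time-dependent coefficients}, Comm. Partial Differential Equations 32 (2007), 1737--1758.

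\bibitem{FQZZ} S.-R. Fu, D. Qiu, T. Zheng and T. Zhou, \emph{Stable determination of coefficients for the nonlinear third-order acoustic equations}, arXiv:2609.12974.

\bibitem{FI} A. V. Fursikov and O. Yu. Imanuvilov, \emph{Controllability of evolution equations}, Lecture Notes Series 34, Seoul National University, 1996.

\bibitem{Hormander} L. H\"ormander, \emph{The analysis of linear partial differential operators IV}, Springer, 1985.

\bibitem{Isakov} V. Isakov, \emph{An inverse hyperbolic problem with many boundary measurements}, Comm. Partial Differential Equations 16 (1991), 1183--1195.

\bibitem{KKL} A. Katchalov, Y. Kurylev and M. Lassas, \emph{Inverse boundary spectral problems}, Chapman \& Hall/CRC, 2001.

\bibitem{KKLO} Y. Kian, Y. Kurylev, M. Lassas and L. Oksanen, \emph{Unique recovery of lower order coefficients for hyperbolic equations from data on disjoint sets}, J. Differential Equations 267 (2019), 2210--2238.

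\bibitem{KU} K. Krupchyk and G. Uhlmann, \emph{Uniqueness in an inverse boundary problem for a magnetic Schr\"odinger operator with a bounded magnetic potential}, Comm. Math. Phys. 327 (2014), 993--1009.

\bibitem{KL00} Y. Kurylev and M. Lassas, \emph{Gel'fand inverse problem for a quadratic operator pencil}, J. Funct. Anal. 176 (2000), 247--263.

\bibitem{KL02} Y. Kurylev and M. Lassas, \emph{Hyperbolic inverse boundary-value problem and time-continuation of the non-stationary Dirichlet-to-Neumann map}, Proc. Roy. Soc. Edinburgh Sect. A 132 (2002), 931--949.

\bibitem{KLU} Y. Kurylev, M. Lassas and G. Uhlmann, \emph{Inverse problems for Lorentzian manifolds and non-linear hyperbolic equations}, Invent. Math. 212 (2018), 781--857.

\bibitem{LO} M. Lassas and L. Oksanen, \emph{Inverse problem for the Riemannian wave equation with Dirichlet data and Neumann data on disjoint sets}, Duke Math. J. 163 (2014), 1071--1103.

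\bibitem{LR} G. Lebeau and L. Robbiano, \emph{Contr\^ole exact de l'\'equation de la chaleur}, Comm. Partial Differential Equations 20 (1995), 335--356.

\bibitem{LU} J. M. Lee and G. Uhlmann, \emph{Determining anisotropic real-analytic conductivities by boundary measurements}, Comm. Pure Appl. Math. 42 (1989), 1097--1112.

\bibitem{LLR} J. Le Rousseau, G. Lebeau and L. Robbiano, \emph{Elliptic Carleman estimates and applications to stabilization and controllability, Volume I}, Birkh\"auser, 2022.

\bibitem{Lionheart} W. R. B. Lionheart, \emph{Conformal uniqueness results in anisotropic electrical impedance imaging}, Inverse Problems 13 (1997), 125--134.

\bibitem{OAI} OpenAI, \emph{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Pestov} L. Pestov, \emph{Inverse problem of determining absorption coefficient in the wave equation by BC method}, J. Inverse Ill-Posed Probl. 20 (2012), 103--110.

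\bibitem{Robbiano} L. Robbiano, \emph{Th\'eor\`eme d'unicit\'e adapt\'e au contr\^ole des solutions des probl\`emes hyperboliques}, Comm. Partial Differential Equations 16 (1991), 789--800.

\bibitem{Simon} B. Simon, \emph{A new approach to inverse spectral theory, I. Fundamental formalism}, Ann. of Math. 150 (1999), 1029--1057.

\bibitem{SY} P. Stefanov and Y. Yang, \emph{The inverse problem for the Dirichlet-to-Neumann map on Lorentzian manifolds}, Anal. PDE 11 (2018), 1381--1414.

\bibitem{Strichartz} R. S. Strichartz, \emph{Radon inversion---variations on a theme}, Amer. Math. Monthly 89 (1982), 377--384, 420--423.

\bibitem{T95} D. Tataru, \emph{Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem}, Comm. Partial Differential Equations 20 (1995), 855--884.

\bibitem{T99} D. Tataru, \emph{Unique continuation for operators with partially analytic coefficients}, J. Math. Pures Appl. 78 (1999), 505--521.

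\bibitem{UZ} G. Uhlmann and Y. Zhang, \emph{An inverse boundary value problem arising in nonlinear acoustics}, SIAM J. Math. Anal. 55 (2023), 1364--1404.

\bibitem{Wendels} M. Wendels, \emph{Stable determination of the nonlinear parameter in the non-diffusive Westervelt equation from the Dirichlet-to-Neumann map}, arXiv:2510.02553.

\bibitem{YY} T. Yang and Y. Yang, \emph{Linearized boundary control method for damping reconstruction in an acoustic inverse boundary value problem}, arXiv:2603.08888.

\bibitem{Zhang} Y. Zhang, \emph{Nonlinear acoustic imaging with damping}, arXiv preprint, February 2023.

\end{thebibliography}

\end{document}
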